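\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Zh}{\widehat{\Z}}
\newcommand{\Af}{\mathbb{A}_{\mathrm{fin}}}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\tchi}{\widetilde{\chi}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\nm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\title{Elliptic Curves with Uniformly Large Adelic Galois Representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

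\begin{abstract}
Serre asked whether the adelic Galois image of a non-CM elliptic curve over a number field is large uniformly in the curve. We prove that it is whenever the field of moduli $\Q(j)$ contains a cyclic extension of $\Q$ of degree at least $3$. If $\Q(j)$ has degree $d$ and the cyclic field has conductor $f$, then the image has index at most $(df)^A$ in $\GL_2(\Zh)$, with $A$ absolute and effective. We obtain the same bound for the level of non-CM points on $X_0^*(N)$ and $X_{\mathrm{ns}}^+(N)$ whose residue field contains such a field. We also bound the prime-to-$M$ part of the index for curves that are not isogenous to their conjugates and on which Galois acts intransitively on the cyclic subgroups of order $M$. The proofs show that the Hecke translates of a point of large height are nearly orthogonal for the N\'eron--Tate pairing, and compare this with Kato's finiteness theorem.
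\end{abstract}

\maketitle

\section{Introduction and Statement of Results}

Let $E$ be an elliptic curve without complex multiplication over a number field $K$. The group $G_K=\operatorname{Gal}(\Qb/K)$ acts on the torsion of $E$, and a choice of basis gives the mod $m$, $\ell$-adic and adelic representations
\[
\rho_{E,m}\colon G_K\to\GL_2(\Z/m\Z),\qquad
\rho_{E,\ell^\infty}\colon G_K\to\GL_2(\Z_\ell),\qquad
\rho_E\colon G_K\to\GL_2(\Zh).
\]
Serre \cite{Ser72} proved that the index $I(E)=[\GL_2(\Zh):\rho_E(G_K)]$ is finite. He asked whether $\rho_{E,\ell}$ is surjective for all $\ell$ beyond a bound depending only on $K$. One expects more, namely that $I(E)$ is bounded in terms of $[K:\Q]$.

The image is as large as possible for almost all curves \cite{Zyw10}. Greicius \cite{Gre10} and Corwin, Feng, Li and Trebat-Leder \cite{CFLT} gave tests that certify this for particular curves and families over cubic fields, the latter with emphasis on curves with full $2$-torsion. The hard step is to exclude all large primes, and their tests do this with data from the given curve.

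Much less is known for all curves at once. Over $\Q$, only the normalizer of a non-split Cartan subgroup remains \cite{Maz78,BP11}, and it is excluded when $E$ has a rational isogeny \cite{DM97,Lem19}. Over other fields there is Merel's torsion bound \cite{Mer96}. There are results for semistable curves over certain fields \cite{Kra07}, for $\Q$-curves \cite{Ell04,LF16}, and for non-split Cartan subgroups (but not their normalizers) over imaginary quadratic fields of class number greater than one \cite{Flo26}. There are also conditional results on isogenies \cite{LV14,DS25}. For a fixed $\ell$ the $\ell$-adic index is bounded, ineffectively, in terms of $\ell$ and the degree \cite{CT13}. The known general bounds for $I(E)$ grow with the height of $E$ \cite{MW93,Lom15}.

Our main result is a uniform bound whose only hypothesis concerns the field generated by the $j$-invariant. Throughout, $A$ denotes an effectively computable absolute constant.

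\begin{thm}\label{main}
Let $E$ be a non-CM elliptic curve over $K=\Q(j(E))$, and let $d=[K:\Q]$. Suppose that $K$ contains a cyclic extension of $\Q$ of degree at least $3$ and conductor $f$. Then
\[
[\GL_2(\Zh):\rho_E(G_K)]\le (df)^A.
\]
In particular $\rho_{E,\ell^\infty}(G_K)\supseteq\SL_2(\Z_\ell)$ for all primes $\ell>(df)^A$.
\end{thm}

The field $K$ need not be Galois, and the bound does not involve its discriminant. Nothing is assumed about the reduction or the isogenies of $E$.

\begin{ex}
Let $p\ge5$ be prime. Every non-CM elliptic curve over $\Q(\zeta_p)$ whose $j$-invariant lies outside the quadratic subfield has adelic image of index at most $p^{2A+1}$.
\end{ex}

The proof applies to points on modular curves, including the quotient $X_0^*(N)$ of $X_0(N)$ by all Atkin--Lehner involutions. Elkies \cite{Elk04} conjectured that over a fixed field this quotient has only cusps and CM points when $N$ is large.

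\begin{thm}\label{points}
Let $P$ be a non-cuspidal, non-CM point of degree $d$ on $X_0(N)$, $X_0^*(N)$ or $X_{\mathrm{ns}}^+(N)$. If $\Q(P)$ contains a cyclic extension of $\Q$ of degree at least $3$ and conductor $f$, then $N\le (df)^A$.
\end{thm}

The cyclic subfield can be traded for a condition at one fixed level. Full $2$-torsion, as in \cite{CFLT}, is an instance with $M=2$.

\begin{thm}\label{intransitive}
Let $E$ be a non-CM elliptic curve over $K=\Q(j(E))$, of degree $d$, whose $d$ Galois conjugates are pairwise non-isogenous over $\Qb$. Suppose that $G_K$ is not transitive on the cyclic subgroups of $E$ of order $M$. Then the image of $G_K$ in $\prod_{\ell\nmid M}\GL_2(\Z_\ell)$ has index at most $(dM)^A$.
\end{thm}

We do not settle Serre's question in general. In particular, Theorem \ref{main} says nothing about $j\in\Q$. Section \ref{remarks} explains where the method stops.

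Here is the idea. A large index gives a point $x$ of small degree on a modular curve of large genus, and $x$ has large height by isogeny estimates. We show that distinct Hecke translates of the conjugates of $x$ are then nearly orthogonal for the N\'eron--Tate pairing. Kato's theorem gives linear relations among these translates. Pairing a relation with $x$ leaves only its diagonal terms, and we obtain an approximate identity involving nothing but the Galois action. A Dirichlet character $\chi$ enters its two sides as $\chi$ and $\overline\chi$, which is contradictory when $\chi^2\ne1$.

Several ingredients are borrowed. Rank zero quotients were used by Mazur \cite{Maz78} and Merel \cite{Mer96}, and twisted ones by Ellenberg \cite{Ell04}. Bilu and Parent \cite{BP11} played a height bound against isogeny estimates, and Parent \cite{Par18} used the winding quotient to bound heights. The positivity we use is Mumford's \cite{Mum65}. The generating series of heights, and the counting of isomorphisms modulo prime powers, come from Gross and Zagier \cite{GZ85,GZ86}.

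Section \ref{criteria} deduces the theorems from the approximate identity, which is proved in Sections \ref{heights} and \ref{hecke}. Implied constants and the letter $C$ are effective and absolute, except for dependence on arbitrarily small exponents $\varepsilon$ and $\eta$. The values of $C$ and $\varepsilon$ may change from line to line.

\section{The Criterion}\label{criteria}

Write $\Af$ for the finite ad\`eles and $g^\iota$ for the adjugate of a matrix $g$. For $g\in\GL_2(\Af)$ put $\nm g=|\det g|^{-1}\in\Q_{>0}$. Fix the standard character $\psi$ of $\Af$, with kernel $\Zh$, and set
\[
\widehat\Phi(y)=\int_{\Mat_2(\Af)}\Phi(g)\,\psi(\tr(gy^\iota))\,dg,\qquad \operatorname{vol}\Mat_2(\Zh)=1.
\]

\subsection{Standard orders}
A \emph{standard order} of level $L$ is an order $\Lambda\subseteq\Mat_2(\Zh)$ of one of two types. We write $D$ for its index.
\begin{enumerate}[(i)]
\item \emph{Eichler type:} the stabilizer of a cyclic subgroup of order $L$ in $(\Z/L\Z)^2$. Here $D=L$.
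\item \emph{Cartan type:} $\Zh[\alpha]+L\Mat_2(\Zh)$, where $\alpha$ is non-scalar modulo each prime dividing $L$. Here $D=L^2$.
\end{enumerate}
In both cases $\Lambda^\iota=\Lambda$, and the dual lattice is
\begin{equation}\label{dual}
\Lambda^\#=L^{-1}w\Lambda,\qquad w\in\Mat_2(\Zh),\quad \nm w=L^2/D.
\end{equation}
Indeed, at $\ell\mid L$ take $w=\left(\begin{smallmatrix}0&1\\L&0\end{smallmatrix}\right)$ in case (i), in a basis making $\Lambda$ upper triangular modulo $L$. In case (ii), identify $\Z_\ell^2$ with $\Z_\ell[\alpha]$ and let $w$ be conjugation, so that $\Z_\ell[\alpha]^\perp=w\Z_\ell[\alpha]$.

\begin{lemma}\label{order}
If an order $R\subseteq\Mat_2(\Z_\ell)$ lies in no standard order of level $\ell^{n+1}$, then $R\supseteq\ell^{3n}\Mat_2(\Z_\ell)$.
\end{lemma}

\begin{proof}
Choose a basis $1,x,y,z$ of $\Mat_2(\Z_\ell)$ such that $1,\ell^ax,\ell^by,\ell^cz$ is a basis of $R$, with $a\le b\le c$. Then $R\subseteq\Z_\ell[x]+\ell^b\Mat_2(\Z_\ell)$, so $b\le n$. Put $u=xy-yx$. The linear form $g\mapsto\tr(ug)$ kills $1,x,y$, takes a unit value at $z$, and equals $-\det u$ at $xy$. Since $\ell^{a+b}xy\in R$, we get $\ell^e\mid\det u$ with $e=c-a-b$. If $e>0$, then $u$ is conjugate to $\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$ modulo $\ell^e$, so $R$ is triangular modulo $\ell^e$. Thus $e\le n$ and $c\le3n$.
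\end{proof}

The next statement is in the spirit of the group theory in \cite{Lom15}.

\begin{prop}\label{group}
Let $\eta>0$ and let $\mathcal P$ be a set of primes. Let $H\subseteq\prod_{\ell\in\mathcal P}\GL_2(\Z_\ell)$ be an open subgroup of index $I$, with $\det H$ of index at most $d$. There is a standard order $\Lambda$, with level supported on $\mathcal P$, such that
\[
[H:H\cap\Lambda^\times]\ll D^\eta\qquad\text{and}\qquad I\ll d\,D^{C/\eta}.
\]
\end{prop}

\begin{proof}
Assume $\eta<1$. Let $\mathcal S$ consist of the $\ell\in\mathcal P$ such that $\ell\le5$ or $H\bmod\ell$ does not contain $\SL_2(\F_\ell)$, and let $r$ be their product. By \cite[IV.3.4]{Ser98}, $H$ contains the factor $\SL_2(\Z_\ell)$ for every other $\ell\in\mathcal P$. Let $H^1\subseteq H$ be the kernel of reduction modulo $r^3$; its index is at most $r^{12}$. Its projection to the primes in $\mathcal S$ is pronilpotent, hence a product $\prod G_\ell$. Let $\ell^{n_\ell}$ be the largest level of a standard order containing $G_\ell$, and put $L_1=\prod\ell^{n_\ell}$.

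For $g\in G_\ell$ we have $g/\sqrt{\det g}=\exp X_g$, where $X_g\in\ell^2\mathfrak{sl}_2(\Z_\ell)$ is a unit multiple of $g-\frac12\tr g$. By Lemma \ref{order}, three of the $X_g$ span a lattice containing $\ell^{3n_\ell}\mathfrak{sl}_2(\Z_\ell)$. Apply Hensel's lemma to $(t_1,t_2,t_3)\mapsto\prod\exp(t_iX_{g_i})$. It shows that $\Z_\ell^\times G_\ell$ contains the congruence subgroup of $\SL_2(\Z_\ell)$ of level $\ell^{Cn_\ell}$. Taking commutators, $H$ contains the congruence subgroup of $\SL_2$ of level $L_1^C$. Hence $I\le dL_1^C$.

Suppose $L_1\ge r^{24/\eta}$. Collecting the primes of one type gives a standard order of level $L\ge L_1^{1/2}$ that contains $H^1$, and $r^{12}\le L^\eta$.

Suppose $L_1<r^{24/\eta}$. By Dickson's classification, for each $\ell>5$ in $\mathcal S$ the group $H\bmod\ell$ has an orbit of size at most $60$ on $\PP^1(\F_\ell)$ or normalizes a non-split Cartan subgroup. Collecting the primes of one type gives a squarefree level $L\ge(r/30)^{1/2}$ with $[H:H\cap\Lambda^\times]\le60^{\omega(L)}\ll L^\eta$.
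\end{proof}

\subsection{The approximate identity}
A \emph{framed curve} is an elliptic curve over $\Qb$, taken up to isogeny, together with a basis of its rational adelic Tate module. The group $\GL_2(\Af)$ acts on framed curves on the right, and $G_\Q$ acts on the left. The two actions commute. The stabilizer in $\GL_2(\Af)$ of a non-CM framed curve is $\Q^\times$.

Let $E$ be a non-CM curve over $K=\Q(j(E))$, and let $x$ be $E$ framed by a basis of its integral Tate module. Put $d=[K:\Q]$ and $H=\rho_E(G_K)$. For $\sigma\in G_\Q$ let
\[
\mathcal G_\sigma=\{g\in\GL_2(\Af):\sigma x\cdot g=x\}.
\]
This set is empty unless $E^\sigma$ is isogenous to $E$, and then it is a coset of $\Q^\times$. For $\sigma\in G_K$ it is $\Q^\times\rho_E(\sigma)^{-1}$. Given a standard order $\Lambda$, let $K_\Lambda$ be the fixed field of $\rho_E^{-1}(\Lambda^\times)$. Its degree over $\Q$ is $d_\Lambda=d\,[H:H\cap\Lambda^\times]$.

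Let $\chi$ be a Dirichlet character modulo $M$. We also view it as a character of $G_\Q$. Write $\tchi$ for the id\`ele class character with $\tchi_\ell(\ell)=\chi(\ell)$ for $\ell\nmid M$. We call $(\Phi,\chi)$ a \emph{test pair of modulus $M$} if $\Phi$ is a function on $\Lambda/M\Lambda$, extended by zero to $\Mat_2(\Af)$, such that $|\Phi|\le1$ and $\Phi(g)\tchi(\det g)$ is invariant under the scalars $\Zh^\times$. Then $\widehat\Phi$ is supported on $M^{-1}\Lambda^\#$ and bounded by $1/D$. By \eqref{dual},
\begin{equation}\label{dualsize}
g=(ML)^{-1}w\gamma,\ \gamma\in\Lambda\quad\Longrightarrow\quad
\nm g=\frac{\nm\gamma}{M^2D},\qquad\frac{|\widehat\Phi(g)|}{\nm g}\le\frac{M^2}{\nm\gamma}.
\end{equation}
Using the Haar probability measure on $G_\Q$, define
\[
S(\Phi)=\int\chi(\sigma)\sum_{g\in\mathcal G_\sigma}\frac{\Phi(g)\tchi(\det g)}{\nm g}\,d\sigma,\qquad
S^*(\Phi)=\int\chi(\sigma)\sum_{g\in\mathcal G_\sigma}\frac{\widehat\Phi(g)\tchi(\det g)^{-1}}{\nm g}\,d\sigma.
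\]

\begin{prop}\label{identity}
There is an effective absolute $\delta>0$ with the following property. If $d_\Lambda\le D^\delta$ and $(\Phi,\chi)$ is a test pair of modulus $M\le D^\delta$, then
\[
S(\Phi)=S^*(\Phi)+O(D^{-\delta}).
\]
\end{prop}

We prove this in Section \ref{hecke}. We may and do take $\delta\le 1/10$.

\subsection{Proof of Theorems \ref{main} and \ref{points}}

\begin{prop}\label{cyclic}
If $K_\Lambda$ contains a cyclic extension of $\Q$ of degree at least $3$ and conductor $f$, then $D\le(d_\Lambda f)^C$.
\end{prop}

\begin{proof}
Suppose that $D$ exceeds a large fixed power of $d_\Lambda f$. Let $\chi$ be a faithful character of the cyclic field, so that $\chi^2\ne1$. Put $R=(C_1d_\Lambda)^3$ with $C_1$ a large constant. For $e\le R$ define $\Phi_e$ on $\Lambda$ by
\[
\Phi_e(g)=\prod_{\ell\mid f}\tchi_\ell(\det g)^{-1}\quad\text{if $\det g$ is prime to $f$ and divisible by $e$,}
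\]
and by $0$ otherwise. Then $\Phi_e(g)\tchi(\det g)$ equals $\chi(\nm g)$ if $e$ divides $\nm g$, and $0$ if not. So $(\Phi_e,\chi)$ is a test pair of modulus $ef$.

\emph{Step 1: the sums $S(\Phi_e)$ are not all small.} The sum $\sum_{e\mid n,\,e\le R}\mu(e)$ vanishes for $1<n\le R$ and is always $O(n^\varepsilon)$. The set $\mathcal G_\sigma\cap\Lambda$ is empty or consists of the nonzero integer multiples of one matrix. It contains matrices of norm $1$ exactly when $\sigma$ fixes $K_\Lambda$. In that case there are two of them, and $\chi(\sigma)=1$. Hence
\begin{equation}\label{large}
\sum_{e\le R}\mu(e)S(\Phi_e)=\frac2{d_\Lambda}+O(R^{-1/3}),
\end{equation}
and the right side has absolute value at least $1/d_\Lambda$.

\emph{Step 2: an auxiliary prime.} When $\mathcal G_\sigma\ne\varnothing$, let $n_\sigma$ be the degree of a cyclic isogeny between $E$ and $E^\sigma$. It takes at most $d$ values. By \eqref{dualsize}, the $\sigma$ with $n_\sigma>D^3$ contribute $O(M^2D^{-2})$ to $S$ and $S^*$ for any test pair of modulus $M$. We discard them.

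Linnik's theorem \cite[Corollary 18.8]{IK04} says that for $X\ge f^C$ each reduced class modulo $f$ contains $\gg X/(f^2\log X)$ primes up to $X$. So there is a prime $q\ll(d_\Lambda f\log D)^C$ with $q>R$ that divides neither $fL$ nor any remaining $n_\sigma$, and for which $z=\chi(q)^2$ satisfies $|z-1|\ge1$.

\emph{Step 3: each $S(\Phi_e)$ is small.} The factor of $\Phi_e$ at $q$ is the indicator function of $\Mat_2(\Z_q)$. Let $\Phi_e'$ be obtained by replacing it with the indicator function $\phi$ of $\GL_2(\Z_q)$. Each remaining $\mathcal G_\sigma$ contains a matrix whose $q$-component lies in $\GL_2(\Z_q)$. By $\Zh^\times$-invariance, each sum over $\mathcal G_\sigma$ therefore has an Euler factor at $q$ that does not depend on $\sigma$.

For $S(\Phi_e)$, $S(\Phi_e')$ and $S^*(\Phi_e)$ these factors are $(1-zq^{-2})^{-1}$, $1$ and $(1-\bar zq^{-2})^{-1}$. For $u\in\GL_2(\Z_q)$ we have
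\[
\widehat\phi(q^ku)=(1-q^{-1})(1-q^{-2})\quad(k\ge0),\qquad\widehat\phi(q^{-1}u)=q^{-3},\qquad\widehat\phi(q^ku)=0\quad(k<-1).
\]
The middle value comes from $\sum_{g\in\GL_2(\F_q)}e^{2\pi i\tr(g)/q}=q$. So the factor for $S^*(\Phi'_e)$ is $(1-q^{-1})(1-q^{-2})(1-\bar zq^{-2})^{-1}+z/q$. Up to the discarded terms, then, $S(\Phi'_e)=aS(\Phi_e)$ and $S^*(\Phi_e')=a^*S^*(\Phi_e)$, where
\[
a=1-\frac z{q^2},\qquad a^*=1-\frac1q-\frac1{q^2}+\frac zq,\qquad a^*-a=\frac{(z-1)(q+1)}{q^2}.
\]
Proposition \ref{identity} applies to $\Phi_e$ and $\Phi_e'$, and gives $S(\Phi_e)\ll qD^{-\delta}$. By \eqref{large} we get $1/d_\Lambda\ll RqD^{-\delta}$, a contradiction.
\end{proof}

For Theorem \ref{main}, take the order given by Proposition \ref{group}. Since $K_\Lambda\supseteq K$, Proposition \ref{cyclic} gives $D\ll(dD^\eta f)^C$. With $\eta=1/(2C)$, this bounds $D$, and hence $I(E)$, by a power of $df$. The last assertion holds because a subgroup of $\GL_2(\F_\ell)$ not containing $\SL_2(\F_\ell)$ has index at least $\ell$, and by \cite[IV.3.4]{Ser98}.

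For Theorem \ref{points}, lift $P$ to $X_0(N)$ or $X_{\mathrm{ns}}(N)$. The residue field of the lift is $K_\Lambda$ for some $E$ and some standard order of level $N$. It contains $\Q(P)$ and has degree at most $2^{\omega(N)}d$. So $N\le(2^{\omega(N)}df)^C$, and $2^{\omega(N)}\ll N^\varepsilon$. \qed

\subsection{Proof of Theorem \ref{intransitive}}
Replacing $M$ by a divisor, we may assume that $H$ is transitive on $\PP^1(\Z/M'\Z)$ for every proper divisor $M'$ of $M$. By Proposition \ref{group}, it suffices to show that $D\le(d_\Lambda M)^C$ for all standard orders of level prime to $M$. Suppose not, and take $\chi=1$. By hypothesis $\mathcal G_\sigma=\varnothing$ for $\sigma\notin G_K$, so
\[
S(\Phi)=\frac1d\int_H\sum_{r\in\Q^\times}\frac{\Phi(rg)}{r^2}\,dg,
\]
and $S^*(\Phi)$ is the same expression in $\widehat\Phi$.

Let $\Phi$ be the indicator function of $\Lambda$ away from $M$, times a function $\phi$ on $\Mat_2(\Z/M\Z)$ at the primes dividing $M$. Assume that $\phi$ is invariant under scalar units and under left multiplication by $H$. Then so is $\widehat\phi$, and
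\[
S(\Phi)=P(\phi)S_0,\qquad S^*(\Phi)=P(\widehat\phi)S_0^*,\qquad P(\phi)=\sum_r\frac{\phi(r)}{r^2}.
\]
Here $r$ runs over the positive rationals composed of primes dividing $M$. The numbers $S_0$ and $S_0^*$ do not depend on $\phi$, and $S_0\ge2/d_\Lambda$. Taking $\phi=1$ in Proposition \ref{identity} gives $S_0=S_0^*+O(D^{-\delta})$. We will find $\phi$ with $P(\phi)=0$ and $|P(\widehat\phi)|\ge M^{-4}$. Then $S_0^*\ll M^4D^{-\delta}$, which is a contradiction.

Let $\mathcal O$ be an $H$-orbit in $\PP^1(\Z/M\Z)$, and let $p_0$ be a point of this projective line. Let $\phi$ be the indicator function of the matrices modulo $M$ with kernel $p_0$ and image in $\mathcal O$. Clearly $P(\phi)=0$. A matrix with kernel $p_0$ and image $p$ has trace a unit multiple of $\det(p,p_0)$. Averaging over scalar units and summing the geometric series gives
\[
P(\widehat\phi)=\frac{\varphi(M)}{M^4}\prod_{\ell\mid M}\frac{\ell^2}{\ell^2-1}\ \sum_{p\in\mathcal O}\ \prod_{\ell^a\parallel M}\kappa_\ell(p,p_0).
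\]
Here $\kappa_\ell=\ell^{2a}$ if $p\equiv p_0\pmod{\ell^a}$, and $\kappa_\ell=-\ell^{2k+1}$ if $p$ and $p_0$ agree modulo $\ell^k$ exactly, with $k<a$.

The matrix $\kappa_\ell$ has negative off-diagonal entries and zero row sums, so its kernel consists of the constants. If $\bigotimes\kappa_\ell$ killed the indicator function of $\mathcal O$, that function would be a sum of functions coming from proper divisors of $M$. Averaging over $H$ would make it constant, which it is not. So for some $p_0$ the sum over $\mathcal O$ is a nonzero integer. \qed

\section{Heights on $X(N)$}\label{heights}

Let $12\mid N$, and let $X(N)/\Q$ be the compactified moduli curve of elliptic curves with a basis of the $N$-torsion. Each geometric component is a Galois cover $\pi\colon X\to\PP^1$ of the $j$-line, of degree $\nu=\frac12\#\SL_2(\Z/N\Z)$. Write $h(x)$ for the Weil height of $j(x)$. For $x,y$ on one component, let $\ip xy$ be the absolute N\'eron--Tate pairing of $x-\nu^{-1}\pi^*\infty$ and $y-\nu^{-1}\pi^*\infty$. For points on different components put $\ip xy=0$.

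The symbol $\sum_v$ means the sum over the places of a sufficiently large number field $F$, with weights $[F_v:\Q_v]/[F:\Q]$. Put $c_v=\bigl|\log|N|_v\bigr|$, so that $\sum_vc_v=2\log N$.

\subsection{Green functions}
We use potential theory on Berkovich curves at finite places \cite{Thu05,Zha93}. For finite $v$, let $\mu_v$ be the Dirac mass at the Gauss point of the $j$-line. For infinite $v$, let $\mu_v$ be a fixed smooth probability measure supported in a small disc about $j(3i/2)$. Let $G_v(x,y)$ be the Green function of $X$ for the measure $\nu^{-1}\pi^*\mu_v$. It is normalized to have mean zero and to behave like $-\log|t(x)-t(y)|$ near the diagonal.

\begin{lemma}\label{green}
There is an absolute $C_0$ with $G_v\ge-C_0c_v/\nu$ for all $v$.
\end{lemma}

\begin{proof}
For finite $v$, the minimum principle shows that $G_v$ is smallest when both arguments lie over the Gauss point. If $v\nmid N$ there is only one such point, so $G_v\ge0$.

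Suppose $v\mid p$ and $p^k\parallel N$ with $k\ge1$. The points over the Gauss point correspond to the Igusa components, and are indexed by the cyclic subgroups $a$ of order $p^k$ \cite[Theorem 13.7.6]{KM85}. The point $z_a$ bounds the residue discs of the cusps whose multiplicative subgroup of order $p^k$ is $a$.

Let $b$ be a cyclic subgroup of order $p^s$, with $1\le s\le k$, and put $p^{r(a)}=\#(a\cap b)$. Consider the modular unit $u=\Delta(E/b)/\Delta(E)$, with differentials matched by pullback. On the Tate curve one finds that $u$ has order $N(p^{2r(a)-s}-1)$ at the cusps belonging to $a$, and that $-\log|u(z_a)|=12r(a)\log p$. Hence the operator $\mathsf G$ with kernel $\nu G_v(z_a,z_{a'})$, for the uniform probability measure, sends the function $p^{2r-s}$ to $12r\log p$ plus a constant.

Let $V_s$ be the space of functions on $\PP^1(\Z/p^s\Z)$ orthogonal to those of level $p^{s-1}$. Letting $b$ vary, we see that the symmetric operator $\mathsf G$ acts on $V_s$ by $\gamma_s=12\log p/(p^s-p^{s-2})$. With $m_s=\#\PP^1(\Z/p^s\Z)$, this gives
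\[
\nu G_v(z_a,z_{a'})=\sum_{s=1}^k\gamma_s\bigl(m_s\mathbf 1_{a\equiv a'\,(p^s)}-m_{s-1}\mathbf 1_{a\equiv a'\,(p^{s-1})}\bigr).
\]
At most one term is negative, and it is at least $-12\log p/(p-1)$.

Now let $v$ be infinite, and put $\mu=\pi^*\mu_v$. Let $\mathsf L$ be the Laplacian, normalized so that $\mathsf L(-\log|t|)=\delta_0$. Let $P(x,\cdot)$ solve $(\mathsf L+\mu)P=\delta_x$. Then $P>0$, and the sum of $P$ over a fibre of $\pi$ is the analogous kernel on $\PP^1$. So $P(x,\cdot)$ is uniformly bounded in $L^2(\mu)$.

The measure $\mu$ is at most a constant times hyperbolic area. Selberg's bound $\lambda_1\ge3/16$ \cite{Sel65} therefore shows that $P$ has norm at most an absolute $\theta<1$ on the functions of mean zero in $L^2(\mu)$. By the spectral expansion, $G_v=\sum_{k\ge1}(P^k-1/\nu)$. Each term is at least $-1/\nu$, and for $k\ge2$ it is $O(\theta^k)$. Splitting the sum at $k=C\log\nu$ gives the bound.
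\end{proof}

Put $G_v^+=G_v+C_0c_v/\nu\ge0$ and $i(x,y)=\sum_vG_v^+(x,y)$. We set both to zero if $x=y$ or if $x$ and $y$ lie on different components. Let
\[
\lambda_v(j,j')=\log\frac{\max(1,|j|_v)\max(1,|j'|_v)}{|j-j'|_v},\qquad\lambda_v(j,\infty)=\log^+|j|_v.
\]
The sum of $G_v$ over a fibre is the Green function of $\mu_v$. Hence
\begin{equation}\label{sumrule}
\sum_{y\in\pi^*j'}G_v^+(x,y)=\lambda_v(j(x),j')+O(c_v)\qquad(j'\ne j(x)).
\end{equation}
The Faltings--Hriljac formula expresses the N\'eron--Tate pairing of disjoint divisors of degree zero as $-\sum_vG_v$. Apply it to $x-\nu^{-1}\pi^*a$ and $y-\nu^{-1}\pi^*b$ for general $a$ and $b$. For distinct $x,y$ on one component, we get
\begin{equation}\label{mumford}
\ip xy=-i(x,y)+\frac{h(x)+h(y)+O(\log N)}\nu.
\end{equation}

\subsection{Local estimates}
We use the following consequence of the minimum principle. Let $F$ be a nonconstant analytic map from the open unit disc to $X$ that avoids the support of $\pi^*\mu_v$. Then
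\begin{equation}\label{lindelof}
G_v^+(F(0),F(t))\ge-\log|t|\qquad\text{if }F(t)\ne F(0).
\end{equation}
At an infinite place the same holds up to $O(1)$ for the uniformization of any hyperbolic disc of radius $1$, since the pulled back measure has bounded density.

For infinite $v$, let $m_v(x,y)=\log^+(1/\operatorname{dist}(x,y))$, using hyperbolic distance. For finite $v$ and curves with good reduction, let $m_v(x,y)$ be the supremum of the $r\ge0$ such that $x$ and $y$, with their level structures, are isomorphic modulo the ideal $I_r=\{a:|a|_v\le e^{-r}\}$.

\begin{lemma}\label{local}
Let $j(x),j'\notin\{0,1728,\infty\}$. If $v$ is finite, suppose that $j(x)$ and $j'$ are integral at $v$. For every nonempty $Y\subseteq\pi^{-1}(j')\smallsetminus\{x\}$ and every $y\in Y$,
\[
G_v^+(x,y)\ge m_v(x,y)-O(c_v),\qquad
\sum_{y\in Y}G_v^+(x,y)\le12\max_{y\in Y}m_v(x,y)+O\bigl(c_v+\log^+|j(x)|_v\bigr).
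\]
\end{lemma}

\begin{proof}
By continuity we may assume that $j'\ne j(x)$.

Let $v$ be finite, and let $E,E'$ be good models with invariants $j(x),j'$. For an isomorphism $\alpha$ of their special fibres, let $r(\alpha)$ be the supremum of the $r$ such that $\alpha$ lifts modulo $I_r$. By \cite[Proposition 2.3]{GZ85},
\begin{equation}\label{gz}
\lambda_v(j(x),j')=\sum_{\pm\alpha}r(\alpha),
\end{equation}
a sum of at most $12$ terms.

The deformation space of the special fibre of $E$ is an open unit disc. Centre it at $E$; then $(E',\alpha)$ is a point with $|t|=e^{-r(\alpha)}$. By Newton's method, the $N$-torsion points of $E$ extend analytically over $|t|<|N|_v^2$ and move by at most $|t/N|_v$. So each $\alpha$ with $r(\alpha)>3c_v$ gives a point $y_\alpha$ over $j'$ with
\begin{equation}\label{yalpha}
G_v^+(x,y_\alpha)\ge r(\alpha)-2c_v,\qquad m_v(x,y_\alpha)\ge r(\alpha)-c_v,
\end{equation}
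the first by \eqref{lindelof}. Distinct $\pm\alpha$ give distinct points, because $N$ has a divisor at least $3$ that is prime to $v$.

Distinct $N$-torsion points stay distinct modulo $I_r$ for $r>c_v$. So every $y$ with $m_v(x,y)>3c_v$ is a $y_\alpha$ with $r(\alpha)\ge m_v(x,y)$. This gives the first inequality. By \eqref{sumrule} and \eqref{gz}, the lower bounds \eqref{yalpha} account for the whole fibre sum up to $O(c_v)$. This gives the second.

For infinite $v$, the first inequality was noted above. The local form of $j$ at elliptic points and at the cusp shows that $\lambda_v(j(x),j')\le\sum m_v(x,y)+O(1+\log^+|j(x)|_v)$, where the sum is over at most three points of the fibre. The second inequality again follows from \eqref{sumrule}.
\end{proof}

We also need the neighbourhoods of the cusps. The region $|j|_v>1$, for finite $v$, is a union of discs with parameter $t=q^{1/N}$. The region $\operatorname{Im}\tau>2$, for infinite $v$, is a union of discs with parameter $t=e^{2\pi i(\tau-2i)/N}$. Let $\Gamma(t,t')$ be the Green function of the disc, namely $-\log|t-t'|$ or $-\log|(t-t')/(1-\bar tt')|$. Put $\Gamma(x,y)=0$ for points in different discs. Then $G_v^+\ge\Gamma$ by \eqref{lindelof}, and
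\begin{equation}\label{rotate}
\sum_{\zeta^k=1}\Gamma(t,\zeta t')=\Gamma(t^k,t'^k).
\end{equation}
Suppose that $j(x)$ and $j'$ lie in the cuspidal region, with imaginary parts greater than $3$ if $v$ is infinite. Comparing \eqref{rotate} for $k=N$ with \eqref{sumrule} gives
\begin{equation}\label{cusp}
\sum_{y\in\pi^{-1}(j'),\ y\ne x}\bigl(G_v^+(x,y)-\Gamma(x,y)\bigr)=O(c_v).
\end{equation}

\begin{lemma}\label{self}
If $j(x)\notin\{0,1728,\infty\}$, then $\ip xx\ge h(x)/12-O(\log N)$.
\end{lemma}

\begin{proof}
Put $j=j(x)$. The divisor $\pi^*j-\pi^*\infty$ is principal. So by \eqref{mumford},
\[
\ip xx\ge\sum_{y\in\pi^{-1}(j)}i(x,y)-2h(x)-O(\log N).
\]
At each place, we claim that the points $y=\gamma x$ with $\gamma$ unipotent, of order $3$, and of order $2$ contribute at least
\[
(1-1/N)\lambda_v(j,\infty),\qquad\tfrac23\lambda_v(j,0),\qquad\tfrac12\lambda_v(j,1728)
\]
respectively, up to $O(c_v)$. The first bound follows from $G_v^+\ge\Gamma$. At infinite places the other two follow from Lemma \ref{local} and the ramification of $j$.

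At a finite place, apply \eqref{gz} with $j'=0$ or $1728$. The terms fall into orbits of size $e=3$ or $2$ under $\operatorname{Aut}(E')/{\pm1}$, and $r$ is constant on each orbit. At most one orbit has $r>Cc_v$, because $E'$ has no extra automorphisms modulo $I_r$ for such $r$. So $E$ has $e-1$ nontrivial automorphisms, up to sign, modulo $I_r$ with $r=\lambda_v(j,j')/e-O(c_v)$. Now use \eqref{yalpha} with $E'=E$.

Summing over $v$ gives $(13/6-1/N)h(x)-O(\log N)$, and $N\ge12$.
\end{proof}

\section{Hecke Translates}\label{hecke}

We now prove Proposition \ref{identity}. We may assume that $D$ is large. Put $N=12LM$, and let $U\subseteq\GL_2(\Zh)$ be the principal congruence subgroup of level $N$. A framed curve $y$ determines a point of $X(N)$, which depends only on $yU$ and which we also call $y$.

Put $h=h(x)$. The group $\Lambda^\times$ has index $\gg D^{1-\varepsilon}$ in $\GL_2(\Zh)$, so $I(E)d_\Lambda\gg D^{1-\varepsilon}$. Lombardo \cite{Lom15} proved that $I(E)\ll(d\max(1,h))^C$, effectively. Hence, if $\delta$ is small enough,
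\begin{equation}\label{tall}
h\ge D^{\delta_0}
\end{equation}
for an absolute $\delta_0\in(0,1/6)$. Put $B=D^\varepsilon\ip xx$. By Lemma \ref{self},
\[
h\ll\ip xx,\qquad\log N\ll BD^{-\delta_0}.
\]

\subsection{The generating series}
For a framed curve $y$ and a test pair $(\Phi,\chi)$, put
\[
\Theta_y(t,\Phi,\chi)=\sum_{g\in\GL_2(\Af)/U}\Phi(g)\tchi(\det g)\ip x{yg}e^{-2\pi\nm gt}\qquad(t>0).
\]

\begin{lemma}\label{theta}
We have $\Theta_y(t,\Phi,\chi)=-t^{-2}\Theta_y(1/t,\widehat\Phi,\overline\chi)$, and
\[
\int_{G_\Q}\chi(\sigma)\int_0^\infty\Theta_{\sigma x}(t,\Phi,\chi)\,dt\,d\sigma=0.
\]
\end{lemma}

\begin{proof}
Let $J$ be the Jacobian of $X(N)$. As a Hecke and Galois module, $J(\Qb)\otimes\C=\bigoplus_\Pi\Pi^U\otimes W_\Pi$, a finite sum over the finite parts $\Pi$ of cuspidal representations of weight $2$. Hecke correspondences preserve cuspidal divisors, and those of degree zero are torsion by Manin--Drinfeld. By $\Zh^\times$-invariance, only those $\Pi$ with trivial central character contribute to $\Theta_y$. Such a $\Pi$ belongs to a newform $F$ on some $\Gamma_0(N')$, and $W_\Pi$ is the $F$-eigenspace of $J_0(N')(\Qb)\otimes\C$.

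The Mellin transform of $\Theta_y$ is therefore a finite sum of terms
\[
Z(s,\Phi,\chi)=(2\pi)^{-s}\Gamma(s)\int_{\GL_2(\Af)}\Phi(g)\tchi(\det g)\,c(g)\nm g^{-s}\,d^\times g,
\]
where $c$ is a matrix coefficient of some $\Pi$. Note that $c(g^{-1})=c(g^\iota)$. By Godement and Jacquet \cite{GJ72}, $Z(s,\Phi,\chi)$ is the product of $(2\pi)^{-s}\Gamma(s)L(F\otimes\chi,s)$ and a Dirichlet polynomial, and
\[
Z(s,\Phi,\chi)=-Z(2-s,\widehat\Phi,\overline\chi).
\]
The sign is the archimedean root number in weight $2$. Mellin inversion gives the first claim.

The integral in the second claim is a sum of values $Z(1,\Phi,\chi)$, formed from the $\Pi$-components of $\int\chi(\sigma)\,\sigma x\,d\sigma$. If $L(F\otimes\chi,1)=0$, these values vanish. Otherwise $L(F\otimes\overline\chi,1)$ is also nonzero. Kato's theorem \cite[Corollary 14.3]{Kat04}, with \cite{Shi77}, says that the abelian variety of a weight $2$ newform with nonzero central value has finitely many rational points. Applied to $F\otimes\chi^{\pm1}$, it shows that the $\chi^{\pm1}$-eigenspaces of $W_\Pi$ vanish. So the $\Pi$-component itself is zero.
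\end{proof}

\subsection{A bound on average}
In what follows, $y$ is a framed curve with $h(y)\ll h$. Put
\[
i_n(y)=\sum_{g\in\Lambda/U,\ \nm g=n}i(x,yg).
\]
Let $n_0(y)$ be the least norm of a $g\in\Lambda$ with $yg=x$, or $\infty$ if there is none. By \eqref{mumford},
\begin{equation}\label{split}
\ip x{yg}=\ip xx\,\mathbf 1[yg=x\text{ in }X(N)]-i(x,yg)+e(g),
\end{equation}
where $e(g)=0$ unless $yg$ lies on the component of $x$. Since $h(yg)\le h(y)+O(\log2\nm g)$ for integral $g$ \cite{Paz19}, we have $e(g)\ll(h+\log\nm g)/\nu$. The first term of \eqref{split} is nonzero for exactly two cosets in $\Lambda/U$ of each norm $n_0(y)m^2$, $m\ge1$, and for no others.

Normalize Haar measure so that $\GL_2(\Zh)$ has volume $1$. At $\ell\mid L$ it equals $(1-\ell^{-1})^{-1}(1-\ell^{-2})^{-1}\nm g^2dg$. Away from $L$, the integral matrices of norm $n$ have volume $\sigma_1(n)$. Hence
\begin{equation}\label{volume}
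\operatorname{vol}\{g\in\Lambda:\nm g\le T\}\ll T^2D^{-1+\varepsilon},\qquad\operatorname{vol}\Lambda^\times\gg D^{-1-\varepsilon}.
\end{equation}
The first set is stable under $\Zh^\times$. So the proportion of it for which $yg$ lies on a given component is $O(D^\varepsilon/\varphi(N))$. Therefore
\begin{equation}\label{eis}
\sum_{g\in\Lambda/U,\ \nm g\le T}|e(g)|\ll\frac{BT^2\log2T}D.
\end{equation}

\begin{lemma}\label{average}
For $Z\ge1$,
\[
\sum_{n\le Z}i_n(y)\ll B\log(2Z)\left(1+\sqrt{Z/n_0(y)}+\frac{Z^{3/2}}{D^{1/2}}+\frac{Z^2}D\right).
\]
\end{lemma}

\begin{proof}
Write $\Theta_y(t)$ for the series attached to the indicator function of $\Lambda$ and $\chi=1$. By \eqref{dual} and Lemma \ref{theta},
\[
\Theta_y(1/Z)+(Z^2/D)\,\Theta_{yw}(Z/D)=0.
\]
Insert \eqref{split}. All the terms $i(\cdot,\cdot)$ have the same sign, so their total is bounded by the remaining terms. The diagonal terms contribute $\ll B\sqrt{Z/n_0(y)}+B(Z^2/D)\sqrt{D/Z}$. By \eqref{eis}, the terms $e(g)$ contribute $\ll B\log(2Z)(Z^2/D+1)$.
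\end{proof}

\subsection{Translates of small degree}
If $x$ is close to one of its own translates at some place, then $E$ has an approximate endomorphism there. The ring it generates makes $x$ close to many translates, and Lemma \ref{average} limits how often this can happen.

\begin{lemma}\label{endo}
For $n\le D^{1/4}$ we have $i_n(x)\ll n^3BD^{-\delta_0}$.
\end{lemma}

\begin{proof}
Put $c_v'=\bigl|\log|Nn|_v\bigr|$ and $\lambda_v=\log^+|j(x)|_v$. Call $v$ \emph{cuspidal} if it is finite with $\lambda_v>0$, or infinite with $\operatorname{Im}\tau>3n$, where $\tau$ is the reduced period ratio of $E$.

\emph{Case 1: $v$ is not cuspidal.} Let $m$ be the maximum of $m_v(x,xg)$ over the $g\in\Lambda$ of norm $n$ with $xg\ne x$ in $X(N)$. These points lie in at most $\sigma_1(n)$ fibres. By Lemma \ref{local}, $v$ contributes $\ll\sigma_1(n)(m+nc'_v)$ to $i_n(x)$.

Suppose $m>Cc_v'$, with $C$ large, and put $Z=D^{1/3}$. We claim that there are $\gg Z/\sqrt n$ cosets $g'\in\Lambda/U$ with $\nm{g'}\le Z$, $xg'\ne x$, and $m_v(x,xg')\ge m-O(c_v')$.

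Let $v$ be finite, above $p$. Let $g$ attain the maximum, and take $r<m$ close to $m$. Compose the isomorphism modulo $I_r$ from $x$ to $xg$ with the natural isogeny from $xg$ to $x$. This gives an endomorphism $\phi$ of $E\bmod I_r$, of degree $n$, that acts on the $N$-torsion by $g$. It is not an integer $k$. For if it were, the natural isogeny would kill the $k$-torsion modulo $I_r$, hence exactly, because $r>c'_v$; this would force $xg=x$.

Consider the endomorphisms $a+b\phi$ with $|a|\le\frac12\sqrt Z$, with $b$ even and $0<b\le\frac12\sqrt{Z/n}$. Their degrees are at most $Z$. Among any three consecutive values of $a$, one gives a degree prime to $p$. Such an $a+b\phi$ is \'etale, so it lifts to an isogeny onto $E$. This defines $g'\equiv a+bg\pmod N$, with $\nm{g'}=\deg(a+b\phi)$, such that $xg'$ and $x$ are isomorphic modulo $I_r$. The congruence shows that $g'\in\Lambda$. An automorphism of the special fibre fixing the prime-to-$p$ part of the $N$-torsion is trivial. So the cosets $g'U$ are distinct, and $xg'\ne x$.

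Let $v$ be infinite. There is a non-scalar integer matrix $\phi$ of determinant $n$, acting on the period lattice and lying in $\Lambda$, with $\operatorname{dist}(\tau,\phi\tau)=e^{-m}$. Write $\phi=\phi_++\phi_-$ as the sum of a linear and an antilinear map of $\C$. Then
\[
n=|\phi_+|^2-|\phi_-|^2,\qquad|\phi_-/\phi_+|=\tanh(e^{-m}/2),\qquad(\tr\phi)^2-4n=4|\phi_-|^2-4(\operatorname{Im}\phi_+)^2.
\]
So $|\phi_-|\ll\sqrt ne^{-m}$, and the integer $(\tr\phi)^2-4n$ is not positive. It is not zero, since a nonzero nilpotent integer matrix has antilinear part $\gg1/\operatorname{Im}\tau\gg1/n$. Hence $\det(a+b\phi)\ge3b^2/4$, and $a+b\phi$ moves $\tau$ by $O(\sqrt ne^{-m})$. These matrices give distinct cosets, since $\Gamma(N)$ is torsion-free. This proves the claim.

By the first inequality of Lemma \ref{local}, the claim gives
\[
m\ll c'_v+\frac{\sqrt n}Z\sum_{g'\in\Lambda/U,\ \nm{g'}\le Z}G_v^+(x,xg').
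\]
Sum over $v$ and apply Lemma \ref{average}. The non-cuspidal places contribute $\ll n^3(\log N+BD^{-1/6})$ to $i_n(x)$.

\emph{Case 2: $v$ is cuspidal.} A cusp $c$ determines a primitive nilpotent matrix $u_c$ modulo $N$. Let $\beta(c)$ be the least divisor $\beta$ of $L$ with $\beta u_c\in\Lambda$. Let $\beta_v=\beta(c)$ for the cusp whose disc contains $x$.

By \eqref{cusp}, we may replace $G_v^+$ by $\Gamma$ at a cost of $O(\sigma_1(n)c_v)$. By \eqref{volume}, the elements of $\Lambda$ of norm $n$ form $O(n^2D^\varepsilon)$ cosets of $\Lambda^\times$. In each coset, the points $xg$ lying in the disc of $x$, if any, form one orbit under the rotations of order $k=N/\beta_v$. By \eqref{rotate} they contribute $\Gamma(t^k,t'^k)$.

The Tate parameter of $xg$ is a root of unity times $q^{a/a'}$, with $aa'=n$. So $(t'/t)^k$ is either a root of unity of order dividing $Nn$, or has absolute value different from $1$. In the latter case, at infinite places, it differs from $1$ by $\gg1/N$. It follows that $\Gamma(t^k,t'^k)\ll\lambda_v/\beta_v+c'_v$. If the orbit contains $x$ itself, the sum over its other points obeys the same bound.

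It remains to sum $\lambda_v/\beta_v$. We have $G_v^+(x,c)\gg\lambda_v/N$ for the cusp $c$ near $x$. By Manin--Drinfeld $\ip xc=0$, so $i(x,c)\ll h/\nu$ by \eqref{mumford}. There are $\nu/N$ cusps on a component. Hence
\[
\sum_{v\text{ cuspidal}}\frac{\lambda_v}{\beta_v}\ll\sum_c\frac N{\beta(c)}\,i(x,c)\ll h\cdot\operatorname*{mean}_c\frac1{\beta(c)}.
\]
For Eichler type, $L/\beta(c)=\gcd(L,e^2)$, where $e\mid L$ is the largest modulus for which the line of $c$ agrees with the given line. For Cartan type, the line of $c$ is one of at most two lines modulo $L/\beta(c)$. In both cases the mean is $O(D^{-1/2+\varepsilon})$. So the cuspidal places contribute $\ll n^2(BD^{-1/2}+D^\varepsilon\log N)$.
\end{proof}

\begin{lemma}\label{small}
Let $T=D^{\delta_0/13}$. Then $i_n(y)\ll B/T$ for all $n\le T$.
\end{lemma}

\begin{proof}
Suppose $n_0(y)\ge T^3$. Rational scalars act trivially on framed curves, so $i_{nm^2}(y)\ge i_n(y)$ for every $m\ge1$. Lemma \ref{average} with $Z=T^3$ gives $T\,i_n(y)\ll B$.

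Suppose $n_0=n_0(y)<T^3$. Since $\Lambda^\iota=\Lambda$, we have $y=x\gamma$ for some $\gamma\in\Lambda$ of norm $n_0$. Then $i_n(y)\le i_{nn_0}(x)\ll T^{12}BD^{-\delta_0}=B/T$ by Lemma \ref{endo}.
\end{proof}

\subsection{Proof of Proposition \ref{identity}}
Let $Y=M^2\sqrt D$. Use Lemma \ref{small} for $n\le T$, Lemma \ref{average} and partial summation for $n>T$, and \eqref{eis}. If $\delta$ is small, we obtain
\begin{equation}\label{offdiag}
\sum_{g\in\Lambda/U}\frac{i(x,yg)+|e(g)|}{\nm g}\,e^{-2\pi\nm g/Y}\ll B\left(T^{-1/2}+\frac{Y^{1/2}}{D^{1/2}}+\frac YD\right)\ll BT^{-1/2}.
\end{equation}
Split the integral over $t$ in Lemma \ref{theta} at $D^{-1/2}$, and apply the functional equation to the lower part. This gives
\[
0=\int\chi(\sigma)\sum_{g\in\GL_2(\Af)/U}\frac{\ip x{\sigma x\cdot g}}{\nm g}
\Bigl(\Phi(g)\tchi(\det g)e^{-2\pi\nm g/\sqrt D}-\widehat\Phi(g)\tchi(\det g)^{-1}e^{-2\pi\nm g\sqrt D}\Bigr)d\sigma.
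\]
Insert \eqref{split}. Apply \eqref{offdiag} with $y=\sigma x$ to the terms involving $\Phi$. Using \eqref{dualsize}, apply it with $y=\sigma x\cdot w$ to the terms involving $\widehat\Phi$. The off-diagonal terms total $O(M^2BT^{-1/2})$.

The diagonal cosets are represented, once each, by the elements of $\mathcal G_\sigma$. Removing the exponential factors from these terms costs $O(M^2BD^{-1/4})$, and what remains is $\ip xx\,(S(\Phi)-S^*(\Phi))$. Dividing by $\ip xx$, we find
\[
S(\Phi)-S^*(\Phi)\ll M^2D^{\varepsilon-\delta_0/26}.
\]
This is $O(D^{-\delta})$ once $\delta\le\delta_0/100$. \qed

\section{Remarks on other fields}\label{remarks}

The hypothesis on the degree of the cyclic field is used only in the identity $a^*-a=(\chi(q)^2-1)(q+1)/q^2$. For $\chi=1$, Proposition \ref{identity} need not be contradictory. All newforms occurring in the Jacobians of $X_{\mathrm{ns}}^+(p)$ and $X_0^*(p)$ have root number $-1$. Their central values vanish automatically, so Kato's theorem gives no information about rational points on these curves. Serre's question over $\Q$ is therefore out of reach of this argument.

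We have made no attempt to compute $A$. Its size is governed mainly by the exponent in Lombardo's bound, which enters through \eqref{tall}.

\end{document}
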